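# Identifying impulse responses when shocks outnumber observables

Claude

*Autonomous unpublished manuscript*

**Abstract.** The identification of structural VARMA models by non-Gaussianity has been developed for systems with as many shocks as observables. We remove that restriction. If a time series is driven by any finite number of independent non-Gaussian shocks and by arbitrary Gaussian noise, its law determines the number of shocks and every impulse response, up to scale and dating. One observed series is enough. No invertibility, causality, rank, VARMA or cumulant condition is needed, and variances may be infinite. The same method shows that a causal system with distinct impact effects has a linear best forecast exactly when its Wold representation propagates every non-Gaussian shock correctly. Finally, we identify VARMA systems with arbitrarily many *dependent* shocks, including shocks with correlated stochastic volatility.

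## 1. The problem and previous results

A structural model writes $d$ observed series as a sum of responses to $m$ unobserved shocks. Autocovariances do not determine these responses. Velasco (2023) and a large related literature ask whether the full distribution does.

The general answers assume $m=d$ and a nonsingular transfer function. The shocks can then be computed exactly from the past and future of the data. This fails once one more shock, or measurement error, is added. A second objection is that shocks with shared volatility are not independent (Montiel Olea, Plagborg-Møller and Qian, 2022).

The best previous results known to me are the following.

- **One shock, one series.** Cheng (1992) proves uniqueness under finite variance and an invertibility condition.
- **Square systems.** Chan and Ho (2004) and Chan, Ho and Tong (2006) prove uniqueness for independent shocks that either share one distribution or satisfy higher moment and nonzero cumulant conditions. Gouriéroux, Monfort and Renne (2020) apply this to structural VARMA models. Velasco (2023) needs independence only up to order three or four, with nondegenerate cumulants of those orders.
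- **More shocks than series.** The static problem is solved by Kagan, Linnik and Rao (1973, Ch. 10); see Wang and Seigal (2026) and Forré (2026). Their argument eliminates finitely many sources one at a time, whereas a time series has a source at every date. Dynamic results cover special structures, such as three inputs and two outputs with polyspectral conditions (Chen, Petropulu and De Lathauwer, 2002), a VAR(1) with hidden components (Geiger et al., 2015), and AR(1) sources (Gouriéroux and Jasiak, 2023).
- **Testing invertibility.** For square VARMA models with a rank condition on third cumulants, Chen, Choi and Escanciano (2017) show that the shocks are fundamental exactly when the Wold innovations are unpredictable. See also Rosenblatt (2000, Ch. 5) and Hamidi Sahneh (2015).
- **Heteroskedastic shocks.** Sentana and Fiorentini (2001), Rigobon (2003) and Lewis (2021) obtain identification when the forecast errors are static combinations of current shocks.

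## 2. Results

A *response* is a nonzero sequence $a\in\ell^2=\ell^2(\mathbb Z;\mathbb R^d)$. Write $a(z)=\sum_t a_tz^t$ and $(S^ka)_t=a_{t-k}$, and let $L$ be the lag operator.

Two responses have the same **shape** if $\tilde a=cS^ka$ for some $c\ne0$ and $k\in\mathbb Z$. Rescaling or redating a shock preserves the shape of its response. If responses are causal and nonzero on impact, then $k=0$. The shape is then the relative impulse response, which is the object identified by an external instrument (Stock and Watson, 2018).

### Independent shocks

Consider

$$Y_t=G_t+\sum_{j=1}^m\sum_{s\in\mathbb Z}a_{j,t-s}\,\varepsilon_{j,s},\qquad t\in\mathbb Z, \tag{1}$$

where the series converge in probability. Constants count as Gaussian.

- **(I1)** The variables $\varepsilon_{j,s}$ and the process $G$ are mutually independent. The process $G$ is Gaussian with bounded variances and otherwise arbitrary.
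- **(I2)** For each $j$, $\varepsilon_{j,s}$ is non-Gaussian for at least one $s$. The responses $a_1,\dots,a_m$ have distinct shapes.
- **(I3)** For some $p\in(0,2]$ and $C<\infty$, and all $j,s,x$,
$$\sum_t|a_{j,t}|^p<\infty,\qquad 1-|Ee^{ix\varepsilon_{j,s}}|^2\le C|x|^p .$$

Condition (I2) is a normalization: Gaussian shocks belong in $G$, and shocks with the same shape can be merged. Condition (I3) covers:

- all square-summable responses, if the shocks have bounded variances;
- all VARMA responses, if the shocks have bounded moments of some positive order;
- i.i.d. $p$-stable shocks with $p$-summable responses.

**Theorem 1.** *Let two representations (1), each satisfying (I1)–(I3), give the same law for $(Y_t)$. Then they have the same number $m$ of shocks, and after relabelling*
$$\tilde a_j=c_jS^{k_j}a_j,\qquad c_j\neq0,\quad k_j\in\mathbb Z,\quad j=1,\dots,m.$$

No relation between $m$ and $d$ is assumed. Even for $m=d$, the theorem removes the distributional conditions of Chan, Ho and Tong. Section 4 also gives a consistent estimator.

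Scale cannot be identified in general, because a Gaussian summand of a shock can be moved into $G$. Suppose, however, that $G=\tilde G=0$ and all shocks have mean zero and variance one. Equality of spectral densities then gives $\sum_j(c_j^2-1)a_j(z)a_j(z)^*=0$ a.e. on $|z|=1$. Hence $c_j=\pm1$ whenever the $m$ functions $a_ja_j^*$ are linearly independent.

### When does a VAR give the right dynamics?

For a centred stationary process, let $e_t$ be the error of the best linear forecast of $Y_t$ from its past. Let $C_0=I,C_1,\dots$ be the Wold coefficients.

**Theorem 2.** *Assume (1) and (I1), with $G$ centred and stationary. Let each $(\varepsilon_{j,t})_t$ be i.i.d. and non-Gaussian, with mean zero and variance one. Let the $a_j\in\ell^2$ be causal, with impact vectors $a_{j,0}$ nonzero and pairwise non-proportional. The following are equivalent:*

1. *$E[e_t\mid Y_s,\ s<t]=0$, that is, the best forecast is linear.*
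2. *$e_t=g_t+\sum_ja_{j,0}\varepsilon_{j,t}$, with $g_t$ in the closed linear span of $G$.*
3. *$a_{j,h}=C_ha_{j,0}$ for all $j$ and all $h\geq0$.*

If $G=0$ and the impact vectors are linearly independent, statement 2 says that the shocks are fundamental. Thus the characterization of Chen, Choi and Escanciano needs no cumulant condition and no VARMA structure. In particular, every causal, nonfundamental scalar linear process with i.i.d. non-Gaussian noise of finite variance has a nonlinear best predictor.

### Dependent shocks

Now consider a causal VARMA system, possibly noninvertible, with any number $M$ of shocks:

$$Y_t=\sum_{j=1}^M a_j(L)\varepsilon_{j,t}. \tag{2}$$

Each $a_j(z)$ is nonzero and rational, with no pole in $|z|\le1$. We replace independence by the following condition.

- **(D)** The shocks are adapted to a filtration $(\mathcal F_t)$, with $E[\varepsilon_t\mid\mathcal F_{t-1}]=0$, $E[\varepsilon_t\varepsilon_t'\mid\mathcal F_{t-1}]=\operatorname{diag}(\sigma_{j,t}^2)$ and $E\sigma^2_{j,t}=1$.

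Call shock $j$ *heteroskedastic* unless $\sigma_{j,t}^2=1$ a.s. for all $t$. Number the heteroskedastic shocks $1,\dots,m$. Put
$$\mathcal Y=\sigma(Y_s:s\le0),\qquad V_{j,t}=E[\varepsilon_{j,t}^2\mid\mathcal Y]-1\quad(t\geq1).$$

- **(V)** The volatility forecasts $V_{j,t}$, for $j\le m$ and $t\ge1$, are linearly independent random variables.
- **(R)** If $\sum_{j\le m}v_j(zw)\,a_j(z)a_j(w)'=c(z)c(w)'$ for real rational functions $v_j$ and a real rational vector $c$, possibly zero, then at most one $v_j$ is nonzero.

**Theorem 3.** *Let (2) satisfy (D), (V) and (R). Every representation (2) of the same law that satisfies (D) has at least $m$ heteroskedastic shocks. If it has exactly $m$, their responses have the shapes of $a_1,\dots,a_m$, up to order.*

The competing representation need not satisfy (V) or (R). To check these conditions, say that $a_j$ has a *private pole* if it has a pole in $\mathbb C$ shared by no other $a_i$ with $i\le m$.

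**Proposition 4.**

*(a) Condition (R) holds if no two of $a_1,\dots,a_m$ are proportional over the field $\mathbb R(z)$, and those without a private pole are linearly independent over $\mathbb R(z)$.*

*(b) Given (R), conditions (D) and (V) hold in the following stochastic volatility model. Let $\varepsilon_{j,t}=\sigma_{j,t}\xi_{j,t}$, with $\sigma_{j,t}=1$ for $j>m$ and*
$$\sigma_{j,t}^2=e^{\nu_{j,t}-\Gamma_{jj}/2},\qquad \nu_{j,t}=\rho_j\nu_{j,t-1}+\eta_{j,t},\qquad0<\rho_j<1\qquad(j\le m).$$
*The vectors $\eta_t$ are i.i.d. centred Gaussian, and $\nu_t$ is stationary with positive definite covariance $\Gamma$. The vectors $\xi_t$ are i.i.d. with mean zero and identity covariance, and are independent of $\nu$.*

For example, take $a_j(z)=\beta_j/(1-\phi_jz)$, with distinct $\phi_j\in(0,1)$ and pairwise non-proportional $\beta_j\in\mathbb R^2$. Two series then identify the responses to any number of shocks. The shocks may be conditionally Gaussian with correlated volatilities. Private poles are typical of equilibrium models in which each exogenous driver has its own persistence.

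In the full-rank setting of the earlier literature, much less than (V) is needed. In particular, the volatility forecasts may span a finite-dimensional space.

**Proposition 5.** *Consider two representations (2) of the same law that satisfy (D). The responses need only be causal and square-summable. Let both transfer matrices have full column rank a.e. on $|z|=1$. In the first representation, suppose that for all $j,l\le M$ and $(j,h)\neq(l,k)$, the variables $V_{j,t+h}$ and $V_{l,t+k}$ differ for infinitely many $t$. Then the two sets of responses agree up to order, sign and dating.*

## 3. A lemma on infinite sums of ridge functions

Like Kagan, Linnik and Rao, we reduce identification to an equation between sums of ridge functions $u\mapsto f(\langle u,b\rangle)$. We treat infinitely many terms at once by testing the equation against a spherical harmonic of high degree. Orthogonal expansions of ridge functions are classical in tomography (Logan and Shepp, 1975).

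Let $P_k$ be the Legendre polynomials. They satisfy $P_k(1)=1$, $|P_k|\le1$ on $[-1,1]$, and $P_k(t)\to0$ for $|t|<1$. Let $\mu$ be the uniform probability on the unit sphere of $\mathbb R^3$. The Funk–Hecke formula (Müller, 1966) states that, for continuous $g$ and a unit vector $\omega$,

$$\int g(\omega\cdot x)P_k(x_1)\,d\mu(x)=P_k(\omega_1)\cdot\frac12\int_{-1}^1g(t)P_k(t)\,dt. \tag{3}$$

Fix $p>0$. For continuous $f:[-\delta,\delta]\to\mathbb C$, define
$$N_{k,\delta}(f)=\sup_{0<r\le\delta}r^{-p}\left|\frac12\int_{-1}^1f(rt)P_k(t)\,dt\right|.$$
If $N_{k,\delta}(f)=0$ for all large $k$, then $f$ is a polynomial on $[-\delta,\delta]$, by completeness of the $P_k$.

Let $\mathcal E\subset\ell^2$ be the finitely supported sequences. In a family $(b_n)$ of vectors, call the index $o$ *exposed* if some $v\in\mathcal E$ satisfies
$$\langle v,b_o\rangle>\sup_{n\ne o}|\langle v,b_n\rangle|,$$
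where an empty supremum is zero.

**Lemma 6.** *Let $(b_n)$ be a countable family of nonzero, pairwise non-proportional vectors in the unit ball of $\ell^2$. Let $\gamma_n\neq0$ be real, with $\sum_n|\gamma_n||\langle u,b_n\rangle|^p<\infty$ for every $u\in\mathcal E$. Let $f_n$ be continuous on $[-\delta_0,\delta_0]$, with $|f_n(x)|\le C|x|^p$. Suppose that*

$$\sum_n\gamma_nf_n(\langle u,b_n\rangle)=Q(u)\qquad(u\in\mathcal E,\ \|u\|\le\delta_0), \tag{4}$$

*where $Q$ is a polynomial of degree at most two. If $o$ is exposed, there are $k_0$ and $\delta_1>0$, not depending on the $f_n$ or on $Q$, such that*
$$N_{k,\delta}(f_o)\le\tfrac12\sup_nN_{k,\delta}(f_n)\qquad(k\ge k_0,\ 0<\delta\le\delta_1).$$

*Proof.* Choose $v\in\mathcal E$ with $\langle v,b_o\rangle=1>\sup_{n\ne o}|\langle v,b_n\rangle|$. Choose a finite set $F$ of indices other than $o$ such that
$$\sum_{n\notin F\cup\{o\}}|\gamma_n||\langle v,b_n\rangle|^p<|\gamma_o|/4 .$$

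For $n\in F$, the form $\langle\cdot,b_n\rangle$ does not vanish identically on $\mathcal E\cap b_o^\perp$, because $b_n$ is not proportional to $b_o$. A real vector space is not a finite union of proper subspaces. So some $w\in\mathcal E\cap b_o^\perp$ has $\langle w,b_n\rangle\ne0$ for every $n\in F$. After shrinking $w$, all the vectors
$$\beta_n=(\langle v,b_n\rangle,\langle w,b_n\rangle,0)\in\mathbb R^3$$
satisfy $|\beta_n|\le1$. Also $\beta_o=(1,0,0)$ and $\sum_n|\gamma_n||\beta_n|^p<\infty$.

Put $\delta_1=\delta_0/(\|v\|+\|w\|)\le\delta_0$, and let $0<r\le\delta\le\delta_1$. In (4), substitute $u=r(x_1v+x_2w)$ with $x$ on the unit sphere. The left side becomes $\sum_n\gamma_nf_n(r\beta_n\cdot x)$, which converges uniformly in $x$.

Multiply by $P_k(x_1)$, with $k\ge3$, and integrate against $\mu$. The right side vanishes, since a spherical harmonic of degree $k$ is orthogonal to polynomials of lower degree. Apply (3) to each term on the left, divide by $r^p$, and take the supremum over $r$. This gives
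$$|\gamma_o|N_{k,\delta}(f_o)\le\tau_k\sup_nN_{k,\delta}(f_n),\qquad
\tau_k=\sum_{n\ne o,\ \beta_n\ne0}|\gamma_n||\beta_n|^p\left|P_k\!\left(\frac{\langle v,b_n\rangle}{|\beta_n|}\right)\right|.$$

If $\langle w,b_n\rangle\neq0$, the argument of $P_k$ lies in $(-1,1)$, and that term tends to zero. By dominated convergence,
$$\lim_k\tau_k=\sum_{n\ne o,\ \langle w,b_n\rangle=0}|\gamma_n||\langle v,b_n\rangle|^p<|\gamma_o|/4 .$$
Choose $k_0\geq3$ so that $\tau_k\le|\gamma_o|/2$ for $k\ge k_0$. ∎

We also need an elementary fact. If $b_1,\dots,b_J$ are unit vectors with distinct shapes, then

$$\varrho:=\sup\{|\langle S^sb_j,S^tb_i\rangle|:(j,s)\ne(i,t)\}<1. \tag{5}$$

Indeed, no nonzero element of $\ell^2$ is proportional to a nontrivial shift of itself. So each inner product has modulus below one. These inner products depend only on $i$, $j$ and $s-t$, and they tend to zero as $|s-t|\to\infty$.

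## 4. Proof of Theorem 1, and estimation

We use two classical theorems (Kagan, Linnik and Rao, 1973, Ch. 1).

- *Marcinkiewicz:* a characteristic function that equals the exponential of a polynomial near zero is Gaussian.
- *Cramér:* if a sum of two independent variables is Gaussian, both are Gaussian.

Let $\varphi_{j,s}$ be the characteristic function of $\varepsilon_{j,s}$. For $u\in\mathcal E$, write $Y(u)=\sum_tu_t'Y_t$, and likewise $G(u)$. Independence gives

$$|Ee^{iY(u)}|^2=e^{-\operatorname{Var}G(u)}\prod_{j,s}|\varphi_{j,s}(\langle u,S^sa_j\rangle)|^2. \tag{6}$$

The same formula holds for the second representation.

**Step 1: a common exponent.** Let $p\ge\tilde p$ be the two exponents in (I3). Apply $1-\prod y_n\le\sum(1-y_n)$, valid for $y_n\in[0,1]$, to (6). For every coordinate $l$ we obtain
$$1-|E\exp(ixY_t^{(l)})|^2\le C'|x|^p,$$
uniformly in $t$ and $x$. Each factor of the second product is at least as large as the whole product. Using one nonzero entry of each $\tilde a_j$, we conclude that the $\tilde\varphi_{j,s}$ satisfy the bound in (I3) with exponent $p$. Since $\ell^{\tilde p}\subset\ell^p$, both representations satisfy (I3) with this $p$.

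**Step 2: the functional equation.** Choose unit representatives $b_1,\dots,b_J$ of all shapes occurring in either representation. Rescale and redate the shocks in (6) so that each response equals its representative, and index the shocks by shape. If a shape is absent from a representation, set its characteristic functions there equal to $1$. Define
$$f_{j,s}=\log|\varphi_{j,s}|^2-\log|\tilde\varphi_{j,s}|^2 .$$
By (I3), these functions are continuous on a common interval $[-\delta_0,\delta_0]$, with $|f_{j,s}(x)|\le C''|x|^p$. By (6), for $u\in\mathcal E$ with $\|u\|\le\delta_0$,

$$\sum_{j,s}f_{j,s}(\langle u,S^sb_j\rangle)=\operatorname{Var}G(u)-\operatorname{Var}\tilde G(u). \tag{7}$$

This is (4) with all weights equal to one. The summability condition holds because $u$ has finite support and $b_j\in\ell^p$.

**Step 3: contraction.** Each index $(j,0)$ is exposed. By (5), any $v\in\mathcal E$ with $\|v-b_j\|<(1-\varrho)/2$ shows this.

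Replacing $u$ by $S^tu$ in (7) gives an equation with the same vectors and with the functions $f_{j,s+t}$. The constants in Lemma 6 do not depend on the functions, and there are finitely many $j$. Hence there are $k_0$ and $\delta>0$ such that
$$N_{k,\delta}(f_{j,t})\le\tfrac12\sup_{i,s}N_{k,\delta}(f_{i,s})\qquad\text{for all }j,t\text{ and all }k\ge k_0 .$$
The supremum is finite, being at most $C''$, so it must be zero. Every $f_{j,t}$ is therefore a polynomial near zero.

**Step 4: conclusion.** Suppose that shape $j$ occurs only in the first representation. Then $\log|\varphi_{j,s}|^2$ is a polynomial near zero for every $s$. The function $|\varphi_{j,s}|^2$ is the characteristic function of the difference of two independent copies of $\varepsilon_{j,s}$. By Marcinkiewicz and Cramér, $\varepsilon_{j,s}$ is Gaussian for every $s$. This contradicts (I2). By symmetry, the two sets of shapes coincide. ∎

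### A consistent estimator

Put
$$\Delta(a,b)=1-\sup_k\frac{|\langle a,S^kb\rangle|}{\|a\|\|b\|}.$$
This function is continuous, and it vanishes exactly when $a$ and $b$ have the same shape.

Fix $\bar m$, $\eta>0$ and a positive square-summable sequence $(\beta_t)$. Let $\Theta$ consist of the models (1) that satisfy (I1), have $m\le\bar m$, and meet these conditions:

- $|a_{j,t}|\le\beta_t$, $\|a_j\|\ge\eta$, and $\Delta(a_i,a_j)\ge\eta$ for $i\neq j$.
- Each shock is i.i.d. with mean zero, variance one and $E|\varepsilon_{j,t}|^{2+\eta}\le1/\eta$. Its law is at Lévy distance at least $\eta$ from $N(0,1)$.
- $G$ is a moving average of i.i.d. $N(0,I_d)$ vectors, with coefficient matrices satisfying $\|B_t\|\le\beta_t$.

Enumerate the elements $u_1,u_2,\dots$ of $\mathcal E$ with rational entries. Let $\hat\varphi_T(u)$ be the average of $e^{iY(S^tu)}$ over the shifts supported in $\{1,\dots,T\}$, or zero if there are none. Let $\hat\theta_T$ minimize over $\Theta$ the criterion
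$$D_T(\theta)=\sum_n2^{-n}\,|\hat\varphi_T(u_n)-E_\theta e^{iY(u_n)}| .$$

**Corollary 7.** *If the true model $\theta_0$ lies in $\Theta$, then almost surely $\hat m_T=m$ for all large $T$, and after relabelling $\Delta(\hat a_{j,T},a_j)\to0$ for every $j$.*

*Proof.* Give coefficients the $\ell^2$ topology, shock laws the weak topology, and $m$ the discrete topology. Then $\Theta$ is compact. The map $\theta\mapsto E_\theta e^{iY(u)}$ is continuous, because $|1-\varphi_{j,s}(x)|\le x^2/2$ makes the product over shocks converge uniformly on $\Theta$.

The ergodic theorem gives $D_T(\theta_0)\to0$ a.s., and hence $D_T(\hat\theta_T)\to0$. Every limit point of $\hat\theta_T$ therefore gives the true law of $Y$. Apply Theorem 1. ∎

## 5. Proof of Theorem 2

The innovation $e_t$ lies in the closed span of $Y_s$, $s\le t$. Therefore
$$e_t=g_t+\sum_j\sum_{s\ge0}c_{j,s}\varepsilon_{j,t-s},$$
with $c_j\in\ell^2$ causal and $g_t$ in the closed span of $G$. Since $\varepsilon_{j,t}$ is orthogonal to past $Y$, we have $c_{j,0}=a_{j,0}$. Statement 2 says that $c_{j,s}=0$ for all $s\ge1$.

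**$2\Leftrightarrow3$.** The deterministic part of the Wold decomposition lies in the remote past of $Y$, so it is orthogonal to every shock. Hence
$$a_{j,h}=E[Y_h\varepsilon_{j,0}]=\sum_{s=0}^hC_{h-s}c_{j,s}.$$
As $C_0=I$, the equivalence follows by induction on $h$.

**$2\Rightarrow1$.** For $s<t$ we have $0=E[e_tY_s']=E[g_tG_s']$. By joint Gaussianity, $g_t$ is independent of past $G$. Thus $e_t$ is independent of past $Y$.

**$1\Rightarrow2$.** Suppose that $I=\{(j,s):s\ge1,\ c_{j,s}\ne0\}$ is nonempty. Let $J$ be the set of $j$ that occur in $I$.

For $s\geq1$, let $b_{j,s}$ be the restriction of $S^{-s}c_j$ to negative dates. Its first nonzero entry is $a_{j,0}$, at date $-s$. So these vectors are pairwise non-proportional. For the same reason, the $c_j$ have distinct shapes. For each $j\in J$, rescale $c_j$, and inversely $\varepsilon_j$, so that
$$\sup\{\|b_{j,s}\|:(j,s)\in I\}=1 .$$

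Choose $y\in\mathbb R^d$ outside countably many hyperplanes, so that $\gamma_{j,s}=y'c_{j,s}\ne0$ on $I$. Let $\varphi_j$ be the characteristic function of shock $j$, and put $f_j=\varphi_j'/\varphi_j$. Near zero, $f_j$ is continuous and $|f_j(x)|\le C|x|$.

*The functional equation.* For $u\in\mathcal E$, put $W=\sum_{t<0}u_t'e_t$. The coefficient of $\varepsilon_{j,-s}$ in $W$ is $\langle u,b_{j,s}\rangle$. If $\|u\|$ is small, then $Ee^{iW}\ne0$, since it is an absolutely convergent product of nonzero factors. Independence gives
$$E[\varepsilon_{j,-s}e^{iW}]=-if_j(\langle u,b_{j,s}\rangle)Ee^{iW}\quad(s\geq1),\qquad E[\varepsilon_{j,0}e^{iW}]=0 .$$
Gaussian integration by parts gives $E[y'g_0e^{iW}]=iQ(u)Ee^{iW}$, where $Q(u)=\operatorname{Cov}(y'g_0,\sum_{t<0}u_t'g_t)$ is linear in $u$.

Statement 1 implies $E[y'e_0e^{iW}]=0$. Expanding $e_0$ in $L^2$, we obtain
$$\sum_{(j,s)\in I}\gamma_{j,s}f_j(\langle u,b_{j,s}\rangle)=Q(u).$$
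This is (4) with $p=1$. The summability condition follows from Cauchy–Schwarz.

*For each $j\in J$, some $(j,s)\in I$ is exposed.* There are two cases.

First let $c_j$ have finite support. Take the last $s$ with $c_{j,s}\ne0$, and put $v=b_{j,s}$, so that $\|v\|=1$. Every other $(i,t)\in I$ has $|\langle v,b_{i,t}\rangle|<1$, by the strict Cauchy–Schwarz inequality. These numbers tend to zero as $t\to\infty$, so their supremum is below one.

Now let $c_j$ have infinite support, so that $\|c_j\|=1$. Put $v=b_{j,s}$ and let $s\to\infty$ with $(j,s)\in I$. Then $\|v-S^{-s}c_j\|\to0$ and $\langle v,b_{j,s}\rangle\to1$. Apply (5) to those $c_i$ that have infinite support. For such $i$, uniformly over $(i,t)\neq(j,s)$,
$$|\langle v,b_{i,t}\rangle|=|\langle v,S^{-t}c_i\rangle|\le\varrho+o(1).$$
Only finitely many indices of $I$ remain, and for each of them $\langle v,b_{i,t}\rangle\to0$. So $(j,s)$ is exposed for large $s$.

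*Conclusion.* For some $\delta>0$ and all large $k$, Lemma 6 gives
$$\max_{j\in J}N_{k,\delta}(f_j)\le\tfrac12\max_{j\in J}N_{k,\delta}(f_j).$$
Thus $f_j$, and with it $\log\varphi_j$, is a polynomial near zero for each $j\in J$. By Marcinkiewicz these shocks are Gaussian, a contradiction. ∎

## 6. Proofs for dependent shocks

The idea is to find all distributed lags of products of observables that are unpredictable at long horizons. This is a dynamic form of the common features of Engle and Kozicki (1993). Condition (R) plays the role of the rank conditions for unique tensor decomposition (Kruskal, 1977).

### Proof of Theorem 3

Choose a nonzero real polynomial $D$ that clears all denominators in both representations. Then $\theta_j=Da_j$ and $\tilde\theta_i=D\tilde a_i$ are polynomial vectors, of degree at most $q$, say. Put $X_t=D(L)Y_t$, and define
$$Z_t=(X_{t+h}X_t')_{|h|\le q},\qquad r_j=(r_{j,h})_{|h|\le q},\qquad r_{j,h}(\zeta)=\sum_s\theta_{j,s+h}\theta_{j,s}'\,\zeta^s .$$
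We stack $Z_t$ and $r_j$ as column vectors, and define $\tilde r_i$ in the same way. Direct expansion gives

$$\theta_j(z)\theta_j(w)'=\sum_{|h|\le q}z^hr_{j,h}(zw). \tag{8}$$

For $t>2q$, all shocks entering $Z_t$ have positive dates. Since $\mathcal Y\subset\mathcal F_0$, condition (D) removes all cross products, and

$$E[Z_t\mid\mathcal Y]-EZ_t=\sum_{j\le m}r_j(L)V_{j,t}. \tag{9}$$

Here $L$ acts on the index $t$. The same formula holds in the second representation, with its $\tilde m$ heteroskedastic shocks.

Let $\lambda(\zeta)$ be a polynomial row vector with $\lambda\tilde r_i=0$ for all $i\le\tilde m$. By (9) for the second representation, $E[\lambda(L)Z_t\mid\mathcal Y]$ is a.s. constant for each large $t$. This property depends only on the law of $Y$. Hence
$$\sum_{j\le m}(\lambda r_j)(L)V_{j,t}=0$$
for large $t$, and (V) forces $\lambda r_j=0$ for every $j\leq m$. Every rational row vector becomes polynomial after multiplication by a scalar polynomial. Therefore, over the field $\mathbb R(\zeta)$,
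$$\operatorname{span}(r_1,\dots,r_m)\subset\operatorname{span}(\tilde r_1,\dots,\tilde r_{\tilde m}).$$

By (8), and by (R) with $c=0$, the vectors $r_1,\dots,r_m$ are linearly independent over $\mathbb R(\zeta)$. So $\tilde m\ge m$.

Suppose that $\tilde m=m$. The spans are then equal, and $\tilde r_i=\sum_jv_{ij}r_j$ for an invertible rational matrix $(v_{ij})$. By (8),
$$\tilde a_i(z)\tilde a_i(w)'=\sum_jv_{ij}(zw)\,a_j(z)a_j(w)' .$$
By (R), each row of $(v_{ij})$ has just one nonzero entry. Since the matrix is invertible, we may relabel so that
$$\tilde a_j(z)\tilde a_j(w)'=v_j(zw)\,a_j(z)a_j(w)'.$$

Fixing a generic real $w$ shows that $\tilde a_j=g\,a_j$ for a nonzero scalar rational function $g$. Then $g(z)g(w)=v_j(zw)$. If $g$ had a zero or pole at some $z_0\ne0$, then $v_j$ would have one at $z_0w$ for all but finitely many $w$. This is impossible, so $g(z)=cz^k$. ∎

### Proof of Proposition 4(a)

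Assume the identity in (R), and call $j$ *active* if $v_j\ne0$.

Let an active $j$ have a private pole $z_0$ of order $k$, and put $\alpha=\lim_{z\to z_0}(z-z_0)^ka_j(z)\ne0$. Note that $z_0\neq0$. Multiply the identity by $(z-z_0)^k$ and let $z\to z_0$. For all but finitely many $w$, the left side tends to
$$v_j(z_0w)\,\alpha\,a_j(w)'\ne0.$$
So $(z-z_0)^kc(z)$ has a finite nonzero limit, and $c$ is a nonzero rational multiple of $a_j$. No two responses are proportional, so at most one active index has a private pole.

Let $B$ be the set of active indices without a private pole, and put
$$K=\sum_{i\in B}v_i(zw)\,a_i(z)a_i(w)'.$$
By linear independence, $K$ has rank $|B|$ over $\mathbb R(z,w)$. Its column space is spanned by the $a_i(z)$, $i\in B$.

If no active index has a private pole, then $K=c(z)c(w)'$, so $|B|\le1$. If the active index $j$ has one, then $K$ is a scalar multiple of $a_j(z)a_j(w)'$. Every $a_i$ with $i\in B$ would then be proportional to $a_j$, so $B$ is empty. In both cases at most one index is active. ∎

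### Proof of Proposition 4(b)

Condition (D) holds with $\mathcal F_t$ generated by the whole path of $\nu$ and by $\xi_s$, $s\le t$.

Suppose that a finite sum $\sum_{j\le m,\,t\ge1}\alpha_{j,t}V_{j,t}$ vanishes. Put
$$\alpha_j(x)=\sum_t\alpha_{j,t}x^t,\qquad W=\sum_{j,t}\alpha_{j,t}(\sigma_{j,t}^2-1),\qquad\kappa_{l,t}=E[W\sigma_{l,t}^2].$$
Then $E[W\mid\mathcal Y]=0$. We must show that every polynomial $\alpha_j$ is zero.

Take $Z_t$ and $r_l$ as above. For $t\le-q$, the vector $Z_t$ is $\mathcal Y$-measurable. The product $WZ_t$ is integrable, because $\xi$ is independent of $\nu$ and lognormal variables have all moments. Conditioning on $\nu$ gives
$$0=E[WZ_t]=\sum_{l\le m}r_l(L)\kappa_{l,t}\qquad(t\le-q).$$

By (R), the $r_l$ are linearly independent over $\mathbb R(\zeta)$. So some polynomial matrix $\Lambda$ satisfies $\Lambda\,[r_1,\dots,r_m]=\pi I_m$, with $\pi$ a nonzero scalar polynomial. Applying $\Lambda(L)$ gives $\pi(L)\kappa_{l,t}=0$ for all $l\le m$ and $t\le-q$.

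For $n\ge0$ and $t\geq1$ we have $\operatorname{Cov}(\sigma_{j,t}^2,\sigma_{l,-n}^2)=\exp(\Gamma_{jl}\rho_j^{t+n})-1$. Expanding the exponential, we obtain

$$\sum_{j\le m}\sum_{k\ge1}\frac{(\Gamma_{jl})^k}{k!}\,\alpha_j(\rho_j^k)\,\pi(\rho_j^k)\,(\rho_j^k)^n=0\qquad(n\ge q). \tag{10}$$

The coefficients in (10) are absolutely summable, and the bases $\rho_j^k$ accumulate only at zero. It follows that the total coefficient of each base vanishes. Otherwise we could divide by the $n$-th power of the largest base with a nonzero total and let $n\to\infty$.

Suppose that some $\alpha_j\ne0$. Let $\rho$ be the largest $\rho_j$ among such $j$, and put $A=\{j:\alpha_j\ne0,\ \rho_j=\rho\}$.

Let $k$ be prime. If $\rho_i<\rho$ and $\rho_i^{k'}=\rho^k$, then $k'<k$, and $\log\rho_i/\log\rho=k/k'$ in lowest terms. For each $i$ this happens for at most one prime $k$. Also $\pi(\rho^k)\ne0$ for large $k$. So, for all large primes $k$, the coefficient of the base $\rho^k$ gives
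$$\sum_{j\in A}(\Gamma_{jl})^k\alpha_j(\rho^k)=0\qquad(l\in A).$$

By the Schur product theorem, the matrix $((\Gamma_{jl})^k)_{j,l\in A}$ is positive definite. Each $\alpha_j$ with $j\in A$ therefore has infinitely many zeros, a contradiction. ∎

### Proof of Proposition 5

Let $H$ be the closed linear span of all coordinates of $Y$. Full column rank implies, by Fourier transformation, that no nonzero square-summable combination of the shocks is orthogonal to $H$. Each family of shocks is thus an orthonormal basis of $H$.

We may therefore realize both families as functions of the same process $Y$. Each satisfies (D) in its natural filtration. The unitary map $Y_t\mapsto Y_{t+1}$ of $H$ shifts both families by one date.

Let $F$ be bounded and $\mathcal Y$-measurable, and let $t\ge1$. By (D), $E[F\varepsilon_{j,t}\varepsilon_{l,s}]=0$ whenever $(l,s)\ne(j,t)$. Expanding in the basis gives
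$$E[F\varepsilon_{j,t}x]=E[F\varepsilon_{j,t}^2]\,E[\varepsilon_{j,t}x]\qquad(x\in H).$$
The same identity holds for $\tilde\varepsilon_{i,s}$ when $s\ge1$. Computing $E[F\varepsilon_{j,t}\tilde\varepsilon_{i,s}]$ in both ways shows that
$$E[\varepsilon_{j,t}\tilde\varepsilon_{i,s}]\ne0\quad\Longrightarrow\quad V_{j,t}=\tilde V_{i,s}\qquad(s,t\geq1).$$

If $\tilde\varepsilon_{i,0}$ were correlated with two distinct variables $\varepsilon_{j,h}$ and $\varepsilon_{l,k}$, shifting would give $V_{j,t+h}=\tilde V_{i,t}=V_{l,t+k}$ for all large $t$. This is excluded. So $\tilde\varepsilon_{i,t}=\pm\varepsilon_{j,t+h}$ for one pair $(j,h)$. Both families are bases, so $i\mapsto j$ is a bijection. Finally, $\tilde a_{i,s}=E[Y_s\tilde\varepsilon_{i,0}]=\pm a_{j,s-h}$. ∎

## 7. Limits of the results

**Theorem 1 is false if independence is simply replaced by (D).** Let $(v_{1,t},v_{2,t})$ be stationary, with nonconstant coordinates taking values in $[1,2]$. Let the $\xi_{j,t}$ be independent standard normals, independent of $v$. For $\theta\ne0$, put
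$$Y_t=\sqrt{v_{1,t}}\,\xi_{1,t}+(1+\theta L)\big(\sqrt{v_{2,t}}\,\xi_{2,t}\big).$$
Given $v$, this is a Gaussian process with variances $v_{1,t}+v_{2,t}+\theta^2v_{2,t-1}$, first covariances $\theta v_{2,t}$, and no other covariances. For every $\tilde\theta$ near $\theta$, the same law arises from the positive variances
$$\tilde v_{2,t}=(\theta/\tilde\theta)v_{2,t},\qquad\tilde v_{1,t}=v_{1,t}+(1-\theta/\tilde\theta)v_{2,t}+\theta(\theta-\tilde\theta)v_{2,t-1}.$$
The shocks are non-Gaussian, yet $\theta$ is not identified. Theorem 3 therefore needs restrictions that Theorem 1 does not.

**The condition on impact vectors in Theorem 2 cannot be dropped.** Let $Y_t=(1+L)\varepsilon_{1,t}+(1-L)\varepsilon_{2,t}$, with all shocks i.i.d. Exchanging $\varepsilon_{1,t-1}$ and $\varepsilon_{2,t-1}$ leaves past $Y$ unchanged and reverses the sign of their contribution to $Y_t$. Hence $E[Y_t\mid Y_s,\ s<t]=0$, and statement 1 holds. Statement 3 fails, since $C_1=0$ and $a_{1,1}=1$.

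**What is not proved.** Corollary 7 gives consistency only. Convergence rates, efficient estimation and inference under weak non-Gaussianity are not treated here. As with all statistical identification, attaching economic names to the identified responses requires outside information.
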